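# All automorphisms of the Calkin algebra are inner in the Miller and Cohen models

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every automorphism of the Calkin algebra is inner in the Miller model, and after adding more than continuum many Cohen reals to any model of ZFC. So this rigidity is consistent with arbitrarily large continuum, and with the existence of nontrivial automorphisms of $\mathcal P(\omega)/\mathrm{Fin}$. In the same models, all automorphisms of the Calkin algebras of $\ell_p$ ($1<p<\infty$) and $c_0$ are inner, and all automorphisms of coronas of separable stable C\*-algebras are Borel.

## 1. Introduction

For a complex Banach space $X$ let $Q(X)=B(X)/K(X)$. Brown, Douglas and Fillmore [2] asked whether the Calkin algebra $Q(\ell_2)$ has an outer automorphism.

### Previous results

Phillips and Weaver [12] constructed outer automorphisms from CH. By an observation of Geschke, $\mathfrak d=\aleph_1$ together with $2^{\aleph_0}<2^{\aleph_1}$ suffices [6, §1]. Farah [6] proved that Todorcevic's Open Colouring Axiom, OCA, implies that all automorphisms are inner. Vignati [16] proved from OCA and Martin's Axiom that all isomorphisms between coronas of separable C\*-algebras are Borel, confirming a conjecture of Coskey and Farah [3].

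To my knowledge, models of OCA were the only known models without outer automorphisms of $Q(\ell_2)$. OCA implies $\mathfrak b=\aleph_2$, and its known models have $\mathfrak c=\aleph_2$. It also implies that all automorphisms of $\mathcal P(\omega)/\mathrm{Fin}$ are trivial [4]. This left two problems.

* Can all automorphisms of $Q(\ell_2)$ be inner when $\mathfrak c>\aleph_2$? Dow [5] solved the analogous problem for $\mathcal P(\omega)/\mathrm{Fin}$.
* Can all automorphisms of $Q(\ell_2)$ be inner while $\mathcal P(\omega)/\mathrm{Fin}$ has nontrivial automorphisms? Farah and Shelah [7] obtained the opposite configuration.

Both have positive answers.

### New results

Throughout, isomorphisms are bounded algebra isomorphisms. They need not preserve an involution. An isomorphism $\Phi:M/J\to M'/J'$ is *Borel* if
$$\{(T,T')\in M\times M':\Phi[T]=[T']\}$$
is Borel. We use the strong operator topology on balls of $B(X)$ and the strict topology on balls of multiplier algebras.

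**Theorem A.** *Consider either of the following models:*

* *the Miller model, obtained from a model of GCH by a countable support iteration of Miller forcing of length $\omega_2$;*
* *the extension of an arbitrary model $V$ by $\kappa$ Cohen reals, where $\kappa>\mathfrak c^V$.*

*In each of them the following hold.*

1. *Every \*-automorphism of $Q(\ell_2)$ is implemented by a unitary of $Q(\ell_2)$.*
2. *If $X=\ell_p$ with $1<p<\infty$, or $X=c_0$, then every automorphism of $Q(X)$ is inner.*
3. *If $A,B$ are separable C\*-algebras and $A$ is stable, then every isomorphism $M(A)/A\to M(B)/B$ is Borel.*

**Corollary B.** *The statement "all automorphisms of the Calkin algebra are inner" is relatively consistent with each of the following:*

1. *$\mathfrak b=\aleph_1$, the continuum is arbitrarily large, and $\mathcal P(\omega)/\mathrm{Fin}$ has nontrivial automorphisms;*
2. *$2^{\aleph_0}<2^{\aleph_1}$.*

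For $X\ne\ell_2$, I know of no earlier proof that Theorem A(2) is even consistent. In Section 5 we check that Farah's CH construction works for these spaces, so the statement is independent of ZFC.

### Method

The set-theoretic argument follows the proof by Haberl, Szewczak and Zdomskyy [8] that the Miller model has no concentrated set of size $\aleph_2$. There, a counterexample yields a function $\psi$ that assigns witnesses to reals. One reflects $\psi$ to an intermediate model and evaluates it at a real built from a countable elementary submodel. A preservation theorem then gives a condition forcing a new real to defeat that witness. As in their sequel [9] on universally meager sets, we use the preservation property $(\dagger)$ in place of the "mildness" of [8].

In Section 2 this scheme gives a Baire category principle for arbitrary functions. In Section 3 we show that an operator is determined, modulo compacts, by countably many relations together with commutation with an *unbounded* family of shifts. The principle replaces this last condition by a Borel one, so isomorphisms are Borel. Section 4 proves in ZFC that Borel automorphisms of $Q(X)$ are inner. For \*-automorphisms of $Q(\ell_2)$ that implication is due to Farah [6]; our proof does not use Hilbert space geometry.

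We use standard descriptive set theory from [11].

## 2. A Baire category principle

Let $\mathcal N\subseteq\omega^\omega$ be the space of strictly increasing functions. "Bounded" refers to eventual domination $\le^*$. Consider the following principle.

**(BG)** *For every function $F:\mathcal N\to2^\omega$ there are continuous maps $\xi:\omega^\omega\to\mathcal N$ and $\eta:\omega^\omega\to2^\omega$ such that*

* *(i) $\{z:\xi(z)\le^*h\}$ is meager for every $h\in\omega^\omega$;*
* *(ii) $\{z:F(\xi(z))=\eta(z)\}$ is nonmeager.*

We use the following property of a forcing $\mathbb P$.

**$(\dagger)$** *Let $\theta$ be sufficiently large, let $N\prec H(\theta)$ be countable with $\mathbb P\in N$, and let $p\in\mathbb P\cap N$. Given countably many dense subsets of $\mathbb P\cap N$, not necessarily in $N$, some $q\le p$ forces that the generic filter meets them all.*

This is the dense-set form of a property of Repovš and Zdomskyy [13], and is a version of Shelah's strong properness. Miller forcing has $(\dagger)$, and $(\dagger)$ is preserved by countable support iterations; see [13] and [9, §2].

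The Cohen forcing $\mathrm{Fn}(I,2)$ has $(\dagger)$ with $q=p$. Indeed, its intersection with $N$ is $\mathrm{Fn}(I\cap N,2)$, whose dense subsets are predense in $\mathrm{Fn}(I,2)$.

**Lemma 2.1.** *In either model of Theorem A, let $\psi$ be a function from reals to reals. There is an intermediate model $W$ such that $\psi\restriction W\in W$, and the final model is an extension of $W$ by a forcing with $(\dagger)$ that adds an unbounded real.*

*Proof.* In the Miller model $V[G]$, the standard reflection argument used in [8] gives $\alpha<\omega_2$ with $\psi\restriction V[G_\alpha]\in V[G_\alpha]$. The remaining forcing is equivalent to a countable support iteration of Miller forcing.

In the Cohen case fix a name $\dot\psi$ and let $\lambda=\mathfrak c^V$. If $|I|=\lambda$, there are $\lambda^{\aleph_0}=\lambda$ nice $\mathrm{Fn}(I,2)$-names for reals. So in $V$ we can choose increasing sets $I_\beta\subseteq\kappa$ of size $\lambda$, for $\beta<\omega_1$, with the following property. To each nice $\mathrm{Fn}(I_\beta,2)$-name $\dot c$ for a real is assigned a nice $\mathrm{Fn}(I_{\beta+1},2)$-name forced to equal $\dot\psi(\dot c)$.

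Put $I=\bigcup_\beta I_\beta$ and $W=V[G\restriction I]$. The assignment of names computes $\psi\restriction W$ in $W$. The remaining forcing is $\mathrm{Fn}(\kappa\setminus I,2)$. ∎

**Theorem 2.2.** *(BG) holds in both models of Theorem A.*

*Proof.* A *code* is a family $c=(a_s,b_s)_{s\in\omega^{<\omega}}$, where $a_s\in\omega^{|s|}$ is strictly increasing, $b_s\in2^{|s|}$, and $s\subseteq t$ implies $a_s\subseteq a_t$ and $b_s\subseteq b_t$. It defines continuous maps
$$\xi_c(z)=\bigcup_na_{z\restriction n},\qquad \eta_c(z)=\bigcup_nb_{z\restriction n}.$$
Call $c$ *admissible* if for every $s$ there is $n$ such that $\{a_t(n):t\supseteq s,\ |t|>n\}$ is infinite. This property is absolute. It implies that each closed set $\{z:\forall n\ \xi_c(z)(n)\le h(n)\}$ is nowhere dense, so it implies (i).

Suppose $F$ is a counterexample to (BG). For each admissible $c$, the set in (ii) is then meager. Choose a sequence $\psi(c)=(U^c_n)_n$ of dense subsets of $\omega^{<\omega}$ such that $F(\xi_c(z))\ne\eta_c(z)$ whenever $z$ has an initial segment in every $U^c_n$.

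Apply Lemma 2.1 to $\psi$, and write the final model as $W[G]$, with $G$ generic for a forcing $\mathbb P$ having $(\dagger)$. Take $x\in\mathcal N$ unbounded over $W$, and let $y=F(x)$. Some $p\in G$ forces that $\dot x\in\mathcal N$ is unbounded over $W$, that $\dot y\in2^\omega$, and the following statement:

> $(*)$ There are no admissible $c\in W$ and $z\in\omega^\omega$ such that $z$ has an initial segment in every $U_n^c$, $\xi_c(z)=\dot x$, and $\eta_c(z)=\dot y$.

Here $(*)$ refers only to $\psi\restriction W$, which belongs to $W$.

Work in $W$. Take a countable $N\prec H(\theta)$ containing $\mathbb P,p,\dot x,\dot y$. Put $p_\emptyset=p$. Given $p_s$, let $(p_{s^\frown i})_{i\in\omega}$ list all conditions in $N$ below $p_s$ that decide the first $|s|+1$ values of $\dot x$ and $\dot y$. Let $a_s,b_s$ be the initial segments of length $|s|$ decided by $p_s$. This defines a code $c\in W$. By elementarity, every $r\le p_s$ in $N$ has an extension of the form $p_{s^\frown i}$.

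The code is admissible. Otherwise there are $s$ and $h\in\omega^\omega\cap W$ with $a_t(n)\le h(n)$ whenever $t\supseteq s$ and $|t|>n$. For some $n$, some $r\le p_s$ forces $\dot x(n)>h(n)$. Since $n$ and $h(n)$ are integers, we can take $r\in N$. Choosing $t\supseteq s$ with $p_t\le r$ and $|t|>n$ gives a contradiction.

Thus $(U_n^c)_n$ is defined and belongs to $W$. For each $s$ and $n$, the set
$$D_{s,n}=\{p_t:t\supsetneq s,\ t\in U_n^c\}\cup\{r\in\mathbb P\cap N:r\perp p_s\}$$
is dense in $\mathbb P\cap N$. By $(\dagger)$, some $q\le p$ forces the generic filter to meet all these sets.

Let $H\ni q$ be generic over $W$. Starting from $s_0=\emptyset$, use $D_{s_n,n}$ to find $s_{n+1}\supsetneq s_n$ with $s_{n+1}\in U_n^c$ and $p_{s_{n+1}}\in H$. Then $z=\bigcup_ns_n$ satisfies $\xi_c(z)=\dot x^H$ and $\eta_c(z)=\dot y^H$. This contradicts $(*)$. ∎

**Remark 2.3.** By restricting to a basic open set, we may assume that the set in (ii) is nonmeager in every nonempty open set. We may also replace $2^\omega$ by any standard Borel space $Y$, if we only require $\eta$ to be Borel. To do this, embed $Y$ as a Borel subset of $2^\omega$ and compose $\eta$ with a Borel retraction onto $Y$.

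## 3. Under (BG), isomorphisms are Borel

From now on $X$ is $c_0$ or $\ell_p$ with $1<p<\infty$. Its unit vector basis is $(e_k)$, and $P_a$ is the coordinate projection onto $a\subseteq\omega$. For a partial injection $f$ of $\omega$, let $w_fe_k=e_{f(k)}$ for $k\in\operatorname{dom}f$, and $w_fe_k=0$ otherwise. We write $w_f^*$ for $w_{f^{-1}}$.

A *pair* $(M,J)$ is either $(B(X),K(X))$, or $(M(A),A)$ for a separable C\*-algebra $A$. Write $S\equiv T$ for $S-T\in J$. Fix an approximate unit $(r_n)$ of $J$: in the first case $r_n=P_{[0,n)}$, and in the second case a sequence of positive contractions. Then
$$\|T\|=\sup_n\|r_nTr_n\|,\qquad \operatorname{dist}(T,J)=\lim_n\|T(1-r_n)\|.$$
Closed balls of $M$ are Polish, the algebraic operations are continuous on balls, and the norm is lower semicontinuous. So $M$ is a standard Borel space and $\operatorname{dist}(\cdot,J)$ is a Borel function.

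Call the pair *stable* if it is $(B(X),K(X))$, or if $A$ is stable. A stable pair has isometries $v_j\in M$ with $v_i^*v_j=\delta_{ij}$ and $\sum_jv_jv_j^*=1$. On $X$, take $v_je_k=e_{\langle j,k\rangle}$ for a bijection $\langle\cdot,\cdot\rangle:\omega^2\to\omega$. For $A\cong A\otimes K(\ell_2)$, take these operators in the second factor.

For $T\in M$ and $x\in\mathcal N$ put
$$T^\infty=\sum_jv_jTv_j^*,\qquad s_x=\sum_jv_{x(j)}v_j^*.$$
The sums converge strongly, respectively strictly. The map $T\mapsto T^\infty$ is an isometric homomorphism, and
$$T^\infty v_j=v_jT,\qquad v_j^*T^\infty=Tv_j^*,\qquad s_xv_j=v_{x(j)},\qquad s_x^*T^\infty s_x=T^\infty.$$
Moreover,
$$\|v_j^*Kv_j\|\to0\quad\text{for every }K\in J.\tag{1}$$

**Lemma 3.1.** *Let $(M,J)$ be stable and $S,T\in M$. Suppose that*

* *(a) $r_n^\infty Sr_n^\infty\equiv(r_nTr_n)^\infty$ for all $n$;*
* *(b) $v_j^*Sv_j\equiv v_0^*Sv_0$ for all $j$;*
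* *(c) $\{x\in\mathcal N:s_x^*Ss_x\equiv S\}$ is unbounded.*

*Then $v_0^*Sv_0\equiv T$.*

*Proof.* Put $S_j=v_j^*Sv_j$. By (a) and (1), for each $n$,
$$\lim_l\|r_n(S_l-T)r_n\|=0.\tag{2}$$
Suppose $\delta=\operatorname{dist}(S_0-T,J)>0$. By (b), $\|S_j-T\|\ge\delta$ for every $j$. Given $j$, choose $n$ with $\|r_n(S_j-T)r_n\|>\delta/2$. By (2) there is $h(j)$ such that
$$\|S_j-S_l\|>\delta/2\quad\text{for all }l\ge h(j).$$
If $s_x^*Ss_x\equiv S$, then (1) gives $\|S_{x(j)}-S_j\|\to0$. Hence $x\le^*h$ for every such $x$, contradicting (c). ∎

**Corollary 3.2.** *Let $(M,J)$ be stable. Suppose an automorphism $\Phi$ of $M/J$ fixes the classes of all $v_j$ and $v_j^*$, of $K^\infty$ for all $K\in J$, and of $s_x$ and $s_x^*$ for an unbounded set of $x$. Then $\Phi$ is the identity.*

*Proof.* Given $T$, let $S$ lift $\Phi[T^\infty]$. Then (a)–(c) hold, so $\Phi[T]=\Phi[v_0^*T^\infty v_0]=[v_0^*Sv_0]=[T]$. ∎

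**Theorem 3.3.** *Assume (BG). If $(M,J)$ is a stable pair and $(M',J')$ is any pair, then every isomorphism $\Phi:M/J\to M'/J'$ is Borel.*

*Proof.* For $x\in\mathcal N$ let $F(x)\in M'\times M'$ consist of lifts of $\Phi[s_x^*]$ and $\Phi[s_x]$. By (BG) and Remark 2.3, there are $\xi$ satisfying (i) and a Borel map $\eta=(\eta_0,\eta_1)$ such that
$$E=\{z:F(\xi(z))=\eta(z)\}$$
is nonmeager in every nonempty open set.

Let $(K_m)$ be norm dense in $J$. Fix lifts $\rho_n,L_m,V_j,V'_j$ of $\Phi[r_n^\infty],\Phi[K_m^\infty],\Phi[v_j],\Phi[v_j^*]$, respectively. Let $R(T,S')$, for $(T,S')\in M\times M'$, be the conjunction of:

* (a′) $\operatorname{dist}(\rho_nS'\rho_n-L_m,J')\le\|\Phi\|\,\|r_nTr_n-K_m\|$ for all $n,m$;
* (b′) $V'_jS'V_j\equiv V'_0S'V_0$ for all $j$;
* (c′) the set $C(S')=\{z:\eta_0(z)S'\eta_1(z)\equiv S'\}$ is comeager.

The relation $R$ is Borel, because the quantifier "for comeager many" preserves Borel sets [11, 16.1].

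*Claim 1. If $S'$ lifts $\Phi[T^\infty]$, then $R(T,S')$ holds.*

Conditions (a′) and (b′) follow by applying $\Phi$ to the identities above. The Borel set $C(S')$ contains $E$. It is therefore nonmeager in every nonempty open set, hence comeager.

*Claim 2. If $R(T,S')$ holds, then $V'_0S'V_0$ lifts $\Phi[T]$.*

Let $S$ lift $\Phi^{-1}[S']$. Letting $K_m$ approach $r_nTr_n$ in (a′) gives (a) of Lemma 3.1, and (b′) gives (b). By (c′), the set $E\cap C(S')$ is nonmeager. By (i), its image under $\xi$ is unbounded. Each $x$ in this image satisfies $s_x^*Ss_x\equiv S$, so (c) holds. Lemma 3.1 gives $v_0^*Sv_0\equiv T$, and applying $\Phi$ proves the claim.

By the two claims,
$$\Phi[T]=[T']\iff\exists S'\,\big(R(T,S')\text{ and }T'\equiv V'_0S'V_0\big),$$
$$\Phi[T]\ne[T']\iff\exists S'\,\big(R(T,S')\text{ and }T'\not\equiv V'_0S'V_0\big).$$
So the graph and its complement are both analytic, and the graph is Borel by Suslin's theorem. ∎

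## 4. Borel automorphisms are inner

**Theorem 4.1 (ZFC).** *Every Borel automorphism of $Q(X)$ is inner.*

We use two standard properties of $X$. First, if $K$ is compact, then $\|K(1-r_n)\|\to0$ and $\|(1-r_n)K\|\to0$. Second, suppose $T_i=P_{I'_i}T_iP_{I_i}$ are uniformly bounded, the sets $I_i$ are pairwise disjoint, and so are the sets $I'_i$. Then $\sum_iT_i$ converges strongly and has norm $\sup_i\|T_i\|$.

We identify bounded scalar sequences with diagonal operators. Note that composing a Borel automorphism with an inner one gives a Borel automorphism.

The first lemma is the diagonal case of the Johnson–Parrott theorem [10], whose usual proof works in $X$.

**Lemma 4.2.** *If $[T]$ commutes with every $[P_a]$, then $T$ is a compact perturbation of a diagonal operator.*

*Proof.* Subtracting the diagonal of $T$, assume that it is zero. Suppose $\delta=\|[T]\|>0$. Then $\|(1-r_n)T(1-r_n)\|\ge\delta$ for all $n$, so there are disjoint finite intervals $I_n$ with $\|P_{I_n}TP_{I_n}\|>\delta/2$.

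The average of $P_aTP_{I_n\setminus a}$ over $a\subseteq I_n$ is $\frac14P_{I_n}TP_{I_n}$. Choose $a_n\subseteq I_n$ with $\|P_{a_n}TP_{I_n\setminus a_n}\|>\delta/8$. For $a=\bigcup_na_n$, the operator $P_aT(1-P_a)$ is not compact, a contradiction. ∎

**Lemma 4.3.** *A Borel automorphism $\Phi$ of $Q(X)$ can be composed with an inner automorphism so that it fixes every $[P_a]$.*

*Proof.* **Step 1: a block lifting.** We use the standard method of stabilizers; compare [6]. The Jankov–von Neumann theorem [11, 18.1] gives a bounded Baire measurable map $L:\mathcal P(\omega)\to B(X)$ with $[L(a)]=\Phi[P_a]$. It is strongly continuous on a dense $G_\delta$ set $\mathcal G=\bigcap_iU_i$, where each $U_i$ is open. We may assume that $\mathcal G$ is invariant under finite changes.

We construct $0=k_0<k_1<\cdots$, $0=n_0<n_1<\cdots$ and $u_i\subseteq(k_i,k_{i+1})$. With $O_i=\{a:a\cap(k_i,k_{i+1})=u_i\}$, we require that $O_i\subseteq U_i$ and that, for $a,a'\in O_i\cap\mathcal G$,
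$$\|(L(a)-L(a'))(1-r_{n_{i+1}})\|\le2^{-i}\quad\text{if $a,a'$ agree above }k_i,\tag{3}$$
$$\|(L(a)-L(a'))r_{n_{i+1}}\|\le2^{-i}\quad\text{if $a,a'$ agree on }[0,k_i].\tag{4}$$

Given $k_i$ and $n_i$, consider the nonempty Polish space $\{t\in\mathcal G:t\subseteq(k_i,\infty)\}$. It is the increasing union of its closed subsets
$$\big\{t:\ \|(L(s\cup t)-L(s'\cup t))(1-r_n)\|\le2^{-i}\text{ for all }s,s'\subseteq[0,k_i]\big\},$$
since the differences involved are compact. For some $n=n_{i+1}>n_i$ this set has an interior point $t_0$.

Put $u_i=t_0\cap(k_i,k_{i+1})$, with $k_{i+1}$ sufficiently large. Then (3) holds. The finitely many points $s\cup t_0$ lie in $\mathcal G\subseteq U_i$, and $a\mapsto L(a)r_{n_{i+1}}$ is norm continuous on $\mathcal G$. So we also get $O_i\subseteq U_i$ and (4).

Put $u=\bigcup_iu_i$, $I_i=[n_i,n_{i+1})$ and $k[a]=\{k_i:i\in a\}$. Every set $u\cup k[a]$ lies in $\bigcap_iO_i\subseteq\mathcal G$. Write $\Lambda(a)=L(u\cup k[a])$.

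Suppose $a,a'$ agree at some $i\ge1$. Let $a''$ agree with $a$ up to $i$ and with $a'$ above $i$. Apply (4) at stage $i$ to $\Lambda(a)-\Lambda(a'')$, and (3) at stage $i-1$ to $\Lambda(a'')-\Lambda(a')$. This gives
$$\|(\Lambda(a)-\Lambda(a'))P_{I_i}\|\le3\cdot2^{-i}.$$
Let $y=\Lambda(\omega)-\Lambda(\emptyset)$ and $y_i=yP_{I_i}$. Use the last estimate with $a'=\omega$ when $i\in a$, and with $a'=\emptyset$ when $i\notin a$. It shows that $\Lambda(a)-\Lambda(\emptyset)-\sum_{i\in a}y_i$ is a norm convergent sum of finite rank operators. Hence
$$\Phi[P_{k[a]}]=[Y_a]\quad\text{for all }a\subseteq\omega,\qquad\text{where }Y_a=\sum_{i\in a}y_i.\tag{5}$$

We have $\liminf_i\|y_i\|>0$, since otherwise $Y_a$ would be compact for some infinite $a$. Each $y_i$ has finite rank, and $\|r_ny_i\|\to0$ for each $n$. So we may pass to a subsequence, make summable perturbations, and relabel, to arrange that (5) still holds, $\inf_i\|y_i\|>0$, and $y_i=P_{I'_i}y_iP_{I_i}$ for pairwise disjoint finite sets $I'_i$.

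**Step 2: the conjugating element.** Choose unit vectors $\zeta_i$ supported in $I_i$ and uniformly bounded functionals $\varphi_i$ supported in $I'_i$, with $\varphi_i(y_i\zeta_i)=1$. Define $Z,Z'\in B(X)$ by $Ze_i=\zeta_i$ and $Z'\zeta=(\varphi_i(\zeta))_i$. Then
$$Y_aZ=Y_\omega ZP_a,\qquad Z'Y_a=P_aZ'Y_\omega,\qquad Z'Y_\omega Z=1.$$
Put $q_a=\Phi[P_{k[a]}]$, $\alpha=q_\omega[Z]$ and $\beta=[Z']q_\omega$. By (5),
$$\beta\alpha=1,\qquad q_a\alpha=\alpha[P_a],\qquad\beta q_a=[P_a]\beta.$$

The idempotent $\alpha\beta=q_\omega\alpha\beta q_\omega$ commutes with every $q_a$, and therefore with every $\Phi[P_b]$. By Lemma 4.2, $\Phi^{-1}(\alpha\beta)$ is the class of a diagonal operator. Being idempotent, it is the class of a coordinate projection. Thus $\alpha\beta=q_a$ for some $a$. Now $[P_a]=\beta q_a\alpha=1$, so $a$ is cofinite and $\alpha\beta=q_\omega$.

Let $w_k$ be the operator $e_i\mapsto e_{k_i}$. Then $g=\beta\,\Phi[w_k]$ is invertible with inverse $\Phi[w_k^*]\,\alpha$, and
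$$g\,\Phi[P_a]\,g^{-1}=\beta q_a\alpha=[P_a]$$
for all $a$. ∎

Let $S_\infty$ be the Polish group of permutations of $\omega$. For a finite partial injection $\sigma$, let $N_\sigma\subseteq S_\infty$ be the set of its extensions. We identify functions with their graphs.

**Lemma 4.4.** *If $\mathcal H$ is comeager in $N_\sigma$ and $f$ is a partial injection, there are $\pi_0,\pi_1\in\mathcal H$ such that $f\setminus(\pi_0\cup\pi_1)$ is finite.*

*Proof.* Say that two pairs *clash* if they have the same first coordinate or the same second coordinate. Remove from $f$ the finitely many pairs that clash with a pair of $\sigma$. Starting from $\sigma_0=\sigma_1=\sigma$, we extend two finite injections and maintain this invariant: every pair of $f$ that clashes with a pair of $\sigma_0\cup\sigma_1$ belongs to $\sigma_0\cup\sigma_1$.

Suppose $\sigma_0$ is extended to an arbitrary finite injection $\sigma_0'$. Add to $\sigma_1$ the finitely many pairs of $f\setminus(\sigma_0\cup\sigma_1)$ that clash with a pair of $\sigma'_0$. These clash with no pair of $\sigma_1$ and with no other pair of $f$. So $\sigma_1$ remains an injection and the invariant is restored. The same works with the roles exchanged.

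Alternating, we can meet countably many dense open sets on both sides and obtain permutations $\pi_0,\pi_1\in\mathcal H$. Every pair of $f$ clashes with a pair of $\pi_0$, so it belongs to $\pi_0\cup\pi_1$. ∎

The next proof adapts the category argument for the triviality of definable coherent families; compare [15].

**Lemma 4.5.** *A Borel automorphism $\Phi$ that fixes every $[P_a]$ can be composed with an inner automorphism so that it fixes every $[w_f]$.*

*Proof.* Since $w_fP_a=P_{f[a]}w_f$, the element $[w_f^*]\Phi[w_f]$ commutes with every $[P_a]$. By Lemma 4.2,
$$\Phi[w_f]=[w_fd_f]$$
for a diagonal operator $d_f$. On $\operatorname{dom}f$ it is unique up to a null sequence, and we may take $d_f(k)$ to be the $(f(k),k)$ matrix entry of a lift of $\Phi[w_f]$. By Jankov–von Neumann, we may therefore assume that the $d_f$ are uniformly bounded and that $\pi\mapsto d_\pi$ is Baire measurable on $S_\infty$.

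If $f$ and $g$ agree on $a$, then $w_fP_a=w_gP_a$. Also $w_gw_f=w_{g\circ f}$. Hence
$$d_f(k)-d_g(k)\to0\quad\text{along }\{k:f(k)=g(k)\},\tag{6}$$
$$d_{g\circ f}(k)-d_g(f(k))\,d_f(k)\to0\quad\text{along }\operatorname{dom}(g\circ f).\tag{7}$$
Limit statements along finite sets are vacuous.

Fix $\varepsilon>0$. By (6), the sets
$$A_n=\{(\pi,\pi'):\forall k\ge n\ (\pi(k)=\pi'(k)\Rightarrow|d_\pi(k)-d_{\pi'}(k)|\le\varepsilon)\}$$
cover $S_\infty^2$. They have the Baire property, so some $A_n$ is comeager in some $N_\sigma\times N_\tau$. By the Kuratowski–Ulam theorem there are a comeager $\mathcal H\subseteq N_\sigma$ and a countable dense $D\subseteq N_\tau$ with $\mathcal H\times D\subseteq A_n$.

For $k\notin\operatorname{dom}\tau$ and $j\notin\operatorname{ran}\tau$, choose $\pi'\in D$ with $\pi'(k)=j$ and put $c_\varepsilon(k,j)=d_{\pi'}(k)$. Put $c_\varepsilon=0$ elsewhere. Then
$$\limsup_{k\in\operatorname{dom}f}|d_f(k)-c_\varepsilon(k,f(k))|\le\varepsilon\tag{8}$$
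for every $f\in\mathcal H$. By Lemma 4.4 and (6), inequality (8) holds for every partial injection $f$.

On $\ell_\infty(\omega^2)$ consider the seminorm $\nu(c)=\lim_m\sup_{k,j\ge m}|c(k,j)|$. It is the quotient seminorm modulo a closed subspace, so it is complete. Any sequence of pairs with both coordinates tending to infinity has a subsequence that forms a partial injection. Therefore (8) gives $\nu(c_\varepsilon-c_{\varepsilon'})\le\varepsilon+\varepsilon'$. Let $c$ be a $\nu$-limit of $(c_{1/m})_m$. For every $f$,
$$d_f(k)-c(k,f(k))\to0\quad\text{along }\operatorname{dom}f.\tag{9}$$

Taking $f=\mathrm{id}$ gives $c(k,k)\to1$. Next,
$$c(k,l)-c(j,l)\,c(k,j)\to0\quad\text{as }\min(k,j,l)\to\infty.\tag{10}$$
Indeed, a sequence of counterexamples could be thinned so that each coordinate is strictly increasing. The partial injections $k\mapsto j$ and $j\mapsto l$ would then contradict (7) and (9).

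Since $c$ is bounded, (10) with $l=k$ shows that $c(k,j)$ is bounded away from zero when $\min(k,j)$ is large. Choose $l_m\to\infty$ so that $\delta(k)=\lim_mc(k,l_m)$ exists for every $k$. After changing finitely many values, $\delta$ is an invertible diagonal operator. By (10),
$$c(k,j)-\delta(k)/\delta(j)\to0\quad\text{as }\min(k,j)\to\infty.$$
Together with (9), this says that $\Phi[w_f]=[\delta^{-1}w_f\delta]$ for every $f$. Conjugating by $[\delta]$ finishes the proof. ∎

*Proof of Theorem 4.1.* By Lemmas 4.3 and 4.5, we may assume that $\Phi$ fixes every $[w_f]$. The operators $v_j,v_j^*,s_x,s_x^*$ have this form. So does $K^\infty$ when $K$ is a matrix unit, and the matrix units span a dense subspace of $K(X)$. By Corollary 3.2, $\Phi$ is the identity. ∎

## 5. Conclusions

*Proof of Theorem A.* By Theorem 2.2, (BG) holds. Theorem 3.3 gives (3), and together with Theorem 4.1 it gives (2).

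For (1), a \*-automorphism of $Q(\ell_2)$ is conjugation by an invertible element $g$, by (2). Since it preserves adjoints, $g^*g$ is central. Hence the unitary $g(g^*g)^{-1/2}$ implements it. ∎

*Proof of Corollary B.* For (1), add $\kappa$ Cohen reals to $L$, where $\kappa\ge\aleph_2$ is regular. Then $\mathfrak b=\aleph_1$, $\mathfrak c=\kappa$, and Theorem A applies. This model has nontrivial automorphisms of $\mathcal P(\omega)/\mathrm{Fin}$, by Shelah and Steprāns [14] for $\kappa=\aleph_2$ and by Brian and Dow [1] in general.

For (2), add $\aleph_{\omega_1}$ Cohen reals to $L$. Then $2^{\aleph_0}=\aleph_{\omega_1}<2^{\aleph_1}$ by König's theorem. ∎

Finally, we check that Theorem A(2) is not provable in ZFC for any of the spaces considered. The construction is Farah's.

**Proposition 5.1.** *Under CH, $Q(X)$ has an outer automorphism.*

*Proof.* For $\alpha,\beta\in\mathbb T^\omega$ and finite $I\subseteq\omega$ put
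$$\Delta_I(\alpha,\beta)=\max_{i,j\in I}|\alpha(j)/\alpha(i)-\beta(j)/\beta(i)|.$$
Here a partition means a partition of $\omega$ into consecutive finite intervals. Under CH, the proof of [6, Theorem 1.1] gives partitions $(E_n^\gamma)_n$ and sequences $\alpha_\gamma\in\mathbb T^\omega$, for $\gamma<\omega_1$, with these properties:

1. For every partition $(I_n)$ there is $\gamma$ such that all but finitely many sets $I_n\cup I_{n+1}$ lie in sets of the form $E^\gamma_m\cup E^\gamma_{m+1}$.
2. If $\gamma<\gamma'$, then $\Delta_{E_n^\gamma\cup E_{n+1}^\gamma}(\alpha_\gamma,\alpha_{\gamma'})\to0$.
3. For every $\beta\in\mathbb T^\omega$ there is $\gamma$ with $\limsup_n\Delta_{E_n^\gamma}(\alpha_\gamma,\beta)>0$.

Let $T\in B(X)$. Since all $Tr_n$ and $r_nT$ are compact, there is a partition $(I_n)$ with $\|P_{I_i}TP_{I_j}\|\le2^{-\max(i,j)}$ whenever $|i-j|\ge2$. Modulo compacts, $T$ is then a sum of two block diagonal operators whose blocks lie in sets $I_n\cup I_{n+1}$.

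On a block $I$, the sequence $\alpha_{\gamma'}$ is within $\Delta_I(\alpha_\gamma,\alpha_{\gamma'})$ of a unimodular multiple of $\alpha_\gamma$. So by properties 1 and 2, $[\alpha_\gamma T\alpha_\gamma^{-1}]$ is eventually constant in $\gamma$. Call its eventual value $\Phi[T]$. This defines an isometric automorphism, whose inverse is obtained in the same way from the $\alpha_\gamma^{-1}$.

Suppose $\Phi$ is inner. It fixes every $[P_a]$, so by Lemma 4.2 it is implemented by an invertible diagonal operator $\delta$. Apply property 3 to $\beta=\delta/|\delta|$. We get $\gamma$, $\varepsilon>0$ and an infinite partial injection $f$, with $k$ and $f(k)$ always in the same interval of $E^\gamma$, such that
$$|\alpha_\gamma(f(k))/\alpha_\gamma(k)-\beta(f(k))/\beta(k)|\ge\varepsilon\quad\text{for all }k\in\operatorname{dom}f.$$
But $[\delta w_f\delta^{-1}]=\Phi[w_f]=[\alpha_\gamma w_f\alpha_\gamma^{-1}]$, so
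$$\delta(f(k))/\delta(k)-\alpha_\gamma(f(k))/\alpha_\gamma(k)\to0.$$
In particular $|\delta(f(k))/\delta(k)|\to1$, so the same limit holds with $\beta$ in place of $\delta$. This is a contradiction. ∎
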